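\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
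\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}
\title{Resonances outside the critical strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The constant term of an Eisenstein series for a cofinite Fuchsian group
is governed by a Dirichlet series that converges absolutely for
$\Re(s)>1$. We prove that this series has infinitely many zeros in that
half-plane unless the invariant trace field of the group is $\Q$. For
groups with integral traces, non-vanishing therefore forces
arithmeticity. In particular, the Hecke triangle group $G_q$ has
resonances outside the critical strip if and only if $q\notin\{3,4,6\}$.
Unlike in the theorems of Saias--Weingartner and Booker--Thorne, no
decomposition into Euler products is available. We use instead the
affine sieve and a rigidity property of zero-free power series in
infinitely many variables.
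\end{abstract}

\maketitle

\section{Introduction}
Booker and Thorne \cite{BT} proved, assuming the Ramanujan conjecture,
that a polynomial in automorphic $L$-functions has zeros with $\Re(s)>1$
unless it is a monomial. This extended theorems of Davenport and
Heilbronn \cite{DH} and of Saias and Weingartner \cite{SW}, and it has
been taken further by Righetti \cite{Ri} and Andersson \cite{An}. The
question behind \cite{BT} is how far, among the Dirichlet series attached
to automorphic forms, non-vanishing in the region of absolute convergence
singles out those with arithmetic structure. The results just mentioned
answer it for congruence groups, where Hecke theory writes the series in
terms of finitely many Euler products. Here we take it up for arbitrary
cofinite Fuchsian groups, which in general have no Hecke operators, and
find that non-vanishing constrains the group itself.

Let $\Gamma\subset\SL_2(\R)$ be a lattice containing $-I$ and having a
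cusp. Conjugate the cusp to $\infty$, so that its stabilizer is
$\Gamma_\infty=\pm\langle U\rangle$, where
$U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The
Eisenstein series of this cusp has constant term $y^s+\varphi(s)y^{1-s}$
there, with
\begin{equation}\label{eq:phi}
\varphi(s)=\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}L(s),\qquad
L(s)=\sum_{\gamma\in\cC}c(\gamma)^{-2s}\qquad(\Re(s)>1).
\end{equation}
Here $\cC$ is the set of non-trivial double cosets in
$\Gamma_\infty\backslash\Gamma/\Gamma_\infty$, and $c(\gamma)\ge1$ is the
absolute value of the lower left entry. When $\Gamma$ has only one cusp
we have $\varphi(s)\varphi(1-s)=1$, and the poles of $\varphi$ with
$\Re(s)<\frac12$ are the \emph{resonances} of $\Gamma$. Zeros with
$\Re(s)>1$ then correspond to resonances with $\Re(s)<0$. For the modular
group, $L(s)=\zeta(2s-1)/\zeta(2s)$, and there are none. For the
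classical one-cusped groups we obtain a complete answer.

\begin{theorem}\label{thm:hecke}
Let $q\ge3$, and let $G_q$ be the group generated by $z\mapsto-1/z$ and
$z\mapsto z+2\cos(\pi/q)$. If $q\notin\{3,4,6\}$ then $G_q$ has infinitely
many resonances with $\Re(s)<0$. If $q\in\{3,4,6\}$, that is, if $G_q$ is
arithmetic, it has none.
\end{theorem}

The first assertion is a case of a theorem about all lattices. Recall
that the \emph{invariant trace field} of $\Gamma$ is
$k_\Gamma=\Q(\tr\gamma^2:\gamma\in\Gamma)$. It may be transcendental over
$\Q$.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\SL_2(\R)$ be a non-uniform lattice with
$k_\Gamma\ne\Q$, and let $\varphi$ be the function \eqref{eq:phi} attached
to any one of its cusps. There is an $\eta>0$ such that, whenever
$1<\sigma_1<\sigma_2\le1+\eta$ and $T$ is sufficiently large,
\[
\#\{s:\ \varphi(s)=0,\ \sigma_1\le\Re(s)\le\sigma_2,\ |\Im(s)|\le T\}
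\gg_{\Gamma,\sigma_1,\sigma_2}T.
\]
\end{theorem}

By Takeuchi's criterion \cite{Ta}, a non-uniform lattice is arithmetic
exactly when $k_\Gamma=\Q$ and its traces are algebraic integers. This
gives the following.

\begin{corollary}\label{cor:arith}
Suppose that the traces of $\Gamma$ are algebraic integers. If
$\varphi(s)\ne0$ for $\Re(s)>1$, then $\Gamma$ is arithmetic.
\end{corollary}

\begin{remarks}\hspace{1cm}
\begin{enumerate}
\item Only countably many conjugacy classes of lattices have
$k_\Gamma=\Q$. Corollary~\ref{cor:arith} applies to every triangle group
with a cusp and to the Veech group of every Teichm\"uller curve.

\item Selberg \cite{Se} studied the horizontal distribution of
resonances, and proved that for one cusp the zeros $\varrho$ of $\varphi$
with $\Re(\varrho)>\frac12$ and $0<\Im(\varrho)\le T$ satisfy
$\sum(\Re(\varrho)-\frac12)\sim\frac1{4\pi}T\log T$. This does not say
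whether any of them has real part greater than $1$. For examples and
computations see \cite{Se,Wi}. The work of Phillips and Sarnak \cite{PS}
suggests that the spectral theory of a cusped surface should reveal
whether it is arithmetic. Their method is deformation, and so it is
suited to generic surfaces. Theorem~\ref{thm:main} applies to individual
groups, including rigid ones.

\item Two cases are not settled here. The first is that of non-arithmetic
lattices with $k_\Gamma=\Q$, which necessarily have non-integral traces.
All of our argument applies to them except for the final contradiction.
The second concerns resonances when there are several cusps. These come
from the determinant of the scattering matrix, whereas
Theorem~\ref{thm:main} is about its diagonal entries. We do obtain
resonances with $\Re(s)<0$ for every finite-index subgroup of a one-cusped
lattice with $k_\Gamma\ne\Q$, since the function $\varphi(s)$ of the larger
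group is an eigenvalue of the scattering matrix of the smaller.

\item The proof is by contradiction and gives no value for $\eta$.
\end{enumerate}
\end{remarks}

\subsection*{Summary of the proof}
We first specialize the entries of $\Gamma$ to algebraic numbers, keeping
the invariant trace field $K$ different from $\Q$. Each $c(\gamma)$ then
determines an ideal $\fn(\gamma)$ in a ring of $S$-integers of $K$. As in
Cassels' work \cite{Ca} on the Hurwitz zeta-function, the prime ideals
serve as independent variables. If $L$ has too few zeros, a winding number
argument shows that the power series in these variables with coefficients
\begin{equation}\label{eq:nu}
\nu(\fn)=\sum_{\fn(\gamma)=\fn}c(\gamma)^{-2}
\end{equation}
has no zeros in the unit polydisc.

In \cite{SW,BT} one constructs a zero by choosing the variables
attached to the large primes. We cannot do this. Our information about
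$\nu$ comes from the affine sieve of Bourgain, Gamburd and Sarnak
\cite{BGS}, and a sieve does not determine how the ideals $\fn(\gamma)$
split into large primes. Instead we introduce $k$ widely separated blocks
of large primes, whose effect is unknown. The sieve shows that the series
grows at most exponentially in $k$. If it has no zeros then its logarithm
grows at most linearly, and this forces the blocks to contribute
independent factors. We deduce that each \emph{individual} coefficient
$\nu(\fs)$, with $\fs$ squarefree, is bounded by a constant times its
local density (Proposition~\ref{prop:rigid}).

Powers of a parabolic element violate this bound as soon as $K\ne\Q$.
Parabolic elements play a comparable part in the arithmeticity criterion of
Geninska and Leuzinger \cite{GL}.

\section{Preliminaries}
From now on we assume that $k_\Gamma\ne\Q$. Implied constants may depend
on $\Gamma$ and on the choices made in Section~\ref{sec:spec}. Any further
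dependence is indicated.

\subsection{Specialization to a number field}\label{sec:spec}
After conjugating by a translation, we may assume that $0$ is equivalent
to $\infty$ under $\Gamma$. Then $\Gamma$ contains a matrix
$W=\left(\begin{smallmatrix}1&0\\w&1\end{smallmatrix}\right)$ with $w>0$.
Let $R\subset\R$ be the ring generated by $1/w$ and the entries of
$\Gamma$. It is finitely generated. Let $\Gamma^{(2)}$ be the subgroup
generated by squares, which has finite index in $\Gamma$.

\begin{lemma}\label{lem:spec}
There is a ring homomorphism $\theta:R\to\overline\Q$ for which
$K=\Q(\theta(\tr\gamma^2):\gamma\in\Gamma)$ is a number field other than
$\Q$. For any such $\theta$ we have $\theta(w)\in K^\times$,
$\theta(\Gamma^{(2)})\subset\SL_2(K)$ and
$\theta(\Gamma)\subset\overline\Q{}^\times\GL_2(K)$.
\end{lemma}
\begin{proof}
Choose $\tau=\tr\gamma^2\notin\Q$. If $\tau$ is algebraic then
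$\theta(\tau)\notin\Q$ for every homomorphism $\theta$, and one exists by
the Nullstellensatz. If $\tau$ is transcendental then, by Chevalley's
theorem, all but finitely many algebraic numbers occur as $\theta(\tau)$,
and we choose an irrational one.

Since $\theta(w)\ne0$, the group $\theta(\Gamma)$ is non-elementary. So
$K$ is the trace field of $\theta(\Gamma^{(2)})$, and the $K$-span of this
group is a quaternion algebra \cite[\S\S3.2--3.3]{MR}. The algebra contains
$U^2-I$ and $\theta(W)^2-I$, and $\theta(w)\in K$ because
$\tr(U^2W^2)=2+4w$. It is therefore $\Mat_{2\times2}(K)$. As
$\theta(\Gamma)$ normalizes it, the last claim follows from the
Skolem--Noether theorem.
\end{proof}

Fix $\theta$. Let $S$ be a finite set of rational primes, including those
that ramify in $K$, and let $\cO$ be the ring of $S$-integers of $K$. We
take $S$ so large that $\theta(w)\in\cO^\times$ and
$\theta(\Gamma)\subset\overline\Q{}^\times\GL_2(\cO)$. Enlarging it further,
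we have the following two facts, for positive integers $q$ with no prime
factor in $S$.
\begin{enumerate}[(i)]
\item The map $\Gamma^{(2)}\to\SL_2(\cO/q\cO)$ is onto. This is
strong approximation \cite{We}. It applies because $K$ is also the
invariant trace field of $\theta(\Gamma^{(2)})$, which is consequently
Zariski dense in $\operatorname{Res}_{K/\Q}\SL_2$.
\item There is an $\eta_0\in(0,\frac14)$ such that, for all cube-free $q$,
the kernel of this map has no Laplace eigenvalue $s(1-s)$ with
$1-2\eta_0\le s<1$.
\end{enumerate}
For (ii) we use a theorem of Salehi Golsefidy \cite{SG}: if a finitely
generated subgroup of $\GL_n(\Q)$ has connected and perfect Zariski
closure, then the Cayley graphs of its reductions modulo cube-free integers
prime to the denominators form a family of expanders. By Burger's
comparison principle, the first non-zero eigenvalue of a finite cover of a
fixed finite-area surface is bounded below by a constant times that of the
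corresponding graph. See the appendix of \cite{EHK} for the non-compact
case.

All ideals below are ideals of $\cO$. We write $\fp$ for a non-zero prime
ideal, $\Nm$ for the norm and $1$ for the unit ideal. If $\theta(\gamma)$
is a scalar multiple of $g\in\GL_2(\cO)$, then
$\theta(c(\gamma))^2=g_{21}^2/\det g$. So there is an ideal $\fn(\gamma)$,
depending only on $c(\gamma)$, with
\[
\theta(c(\gamma))^2\cO=\fn(\gamma)^2.
\]
It may be zero, in which case every ideal divides it. For $\fn\ne0$ we
define $\nu(\fn)$ by \eqref{eq:nu}.

\subsection{Counting double cosets}
Let $\alpha>0$ be the residue of $L$ at $s=1$.

\begin{lemma}\label{lem:count}
Let $q$ be cube-free, with no prime factor in $S$. Let $\Gamma$ act
transitively on a set $X$ through its image in $\PGL_2(\cO/q\cO)$. Suppose
that $x_0\in X$ is fixed by $U$ and that $E\subset X$ is $U$-invariant.
Then $L_E(s)=\sum_{\gamma\in\cC,\,\gamma x_0\in E}c(\gamma)^{-2s}$
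continues meromorphically, and
\[
L_E(s)=\frac{|E|}{|X|}\frac{\alpha}{s-1}+O\bigl(|E|^2|s|^{1/2}\bigr)
\qquad(1-\eta_0\le\Re(s)\le2).
\]
\end{lemma}
\begin{proof}
We may assume that $E$ is a single $U$-orbit, say that of $\tau x_0$, of
size $h$. Let $\Gamma_0$ be the stabilizer of $x_0$. Its cusps $\infty$ and
$\fb=\tau^{-1}\infty$ have widths $1$ and $h$. The condition
$\gamma x_0\in E$ says that $\gamma\in\Gamma_\infty\tau\Gamma_0$, so the
corresponding entry of the scattering matrix of $\Gamma_0$ is
\[
\varphi_{\fb\infty}(s)=\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}
h^{-s}L_E(s).
\]
Its residue at $1$ is the reciprocal of the covolume of $\Gamma_0$, which
gives the main term. By (ii) it has no other pole with
$\Re(s)\ge1-2\eta_0$.

By Shimizu's lemma, the normalized cusp neighborhoods of height $1$ are
embedded and disjoint. Truncate the Eisenstein series of $\infty$ at this
height. Since its norm is non-negative, the Maass--Selberg relation
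\cite[\S6.4]{Iw} gives, for $s=\sigma+it$ with $\sigma>\frac12$ and $t\ne0$,
\[
\sum_{\fb'}|\varphi_{\fb'\infty}(s)|^2
\le1+\frac{2\sigma-1}{|t|}|\varphi_{\infty\infty}(s)|.
\]
Hence $|\varphi_{\fb\infty}(s)|\le1+(2\sigma-1)/|t|$. This suffices for
$|t|\ge1$. For $|t|\le1$, subtract the polar part at $1$, multiply by
$(s-1+2\eta_0)(s-3)$, and apply the maximum principle on the rectangle
$1-2\eta_0\le\sigma\le3$, $|t|\le1$.
\end{proof}

Let $\fd$ be a cube-free ideal. Take $X=\mathbb P^1(\cO/\fd)$, on which
$\Gamma$ is transitive by (i), and $E=\{x_0\}=\{\infty\}$. We obtain,
uniformly in $\fd$,
\begin{equation}\label{eq:Ld}
\sum_{\fd\mid\fn(\gamma)}c(\gamma)^{-2s}
=\frac{\alpha\delta(\fd)}{s-1}+O(|s|^{1/2}),\qquad
\delta(\fd)=\frac1{\Nm\fd}\prod_{\fp\mid\fd}\Bigl(1+\frac1{\Nm\fp}\Bigr)^{-1}.
\end{equation}

Fix a smooth function $f\ge0$, supported in $(-1,1)$, with
$\sum_{j\in\Z}f(x-j)=1$. Define measures on $\cC$ by
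\[
m_j(\mathcal A)=\sum_{\gamma\in\mathcal A}c(\gamma)^{-2}
f\bigl(\log c(\gamma)^2-j\bigr)\qquad(j\ge0).
\]
Their sum gives $\gamma$ the weight $c(\gamma)^{-2}$. Mellin inversion and
a shift of contour to $\Re(s)=1-\eta_0$ turn Lemma~\ref{lem:count} into
\begin{equation}\label{eq:mj}
m_j\{\gamma:\gamma x_0\in E\}=\alpha\frac{|E|}{|X|}+O(|E|^2e^{-\eta_0j}).
\end{equation}
In particular,
\begin{equation}\label{eq:mjd}
m_j\{\gamma:\fd\mid\fn(\gamma)\}=\alpha\delta(\fd)+O(e^{-\eta_0j}).
\end{equation}

Next we show that $\log\Nm\fn(\gamma)$ is almost always of the same order
as $\log c(\gamma)$.

\begin{lemma}\label{lem:height}
There are constants $B\ge1$ and $\beta>0$ such that the following hold for
$j\ge1$.
\begin{enumerate}[(a)]
\item If $\gamma$ is in the support of $m_j$ and $\fn(\gamma)\ne0$, then
$\Nm\fn(\gamma)\le e^{Bj}$.
\item Let $\cP$ be a finite set of primes. Let $\mathcal B_j$ be the set of
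$\gamma$ for which either $\fn(\gamma)=0$, or the part of $\fn(\gamma)$
prime to $\cP$ has norm at most $e^{\beta j}$. Then
$m_j(\mathcal B_j)\ll_\cP e^{-\beta j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h(\gamma)=\sum_v\log\|\theta(\gamma)\|_v$, where $v$ runs over the
places of a number field containing $\theta(R)$ and $\|\cdot\|_v$ is the
operator norm. Then $h$ is subadditive. If $P\in\Gamma$ is parabolic then
$\theta(P)$ is unipotent up to sign, so $h(P^n)\ll_P\log(2+|n|)$.

Fix a base point $z_0$ in the upper half-plane. Cut the geodesic from
$z_0$ to $\gamma z_0$ into cusp excursions and segments of bounded length
over a compact part of the surface. This writes $\gamma$ as a product of
elements of a fixed finite set and powers of finitely many parabolic
elements. An excursion that contributes $P^n$ has length
$2\log(2+|n|)+O(1)$. Hence $h(\gamma)\ll1+d(z_0,\gamma z_0)$. Every double
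coset has a representative with entries $O(c(\gamma))$. So on the support
of $m_j$ the number $\theta(c(\gamma))^2$ has logarithmic height $O(j)$,
which proves (a).

For (b), let $X$ be the conjugacy class of $U$ in the image of $\Gamma$ in
$\PGL_2(\cO/\fp)$, regarded as a set of unipotent matrices, and let $x_0=U$.
By (i), $|X|\gg\Nm\fp^2$. The matrices in $X$ with a given lower left entry
form a $U$-invariant set of size at most $\Nm\fp$. The lower left entry of
$\gamma U\gamma^{-1}$ is $-c(\gamma)^2$. So \eqref{eq:mj}, with
$\Nm\fp\asymp e^{\eta_0j/3}$, gives
\[
m_j\{\gamma:\theta(c(\gamma))^2=a\}
\ll\Nm\fp^{-1}+\Nm\fp^2e^{-\eta_0j}\ll e^{-\eta_0j/3}
\]
uniformly in $a\in\cO$. Two non-zero values of $a$ that have the same
factorization away from $\cP$ differ by an element of a fixed finitely
generated group. That group has $O_\cP(j^r)$ elements of height $O(j)$,
where $r$ is its rank. Thus $O_\cP(j^re^{\beta j})$ values of $a$
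contribute to $m_j(\mathcal B_j)$, and we may take $\beta=\eta_0/7$.
\end{proof}

\subsection{A sieve estimate}
For a finite set of primes $\cP$, a \emph{$\cP$-ideal} is a non-zero ideal
all of whose prime factors lie in $\cP$. By Lemma~\ref{lem:height}(b),
\begin{equation}\label{eq:finite}
\sum_{\fa\text{ a }\cP\text{-ideal}}\nu(\fa)<\infty.
\end{equation}
Also $\nu(1)\ge w^{-2}>0$, since $\fn(W)=1$.

Write $\bar\fa=\prod_\fp\fp^{\min(2,\ord_\fp\fa)}$, and let $\Omega(\fa)$ be
the number of prime factors of $\fa$, counted with multiplicity. Let $\rho$
be the multiplicative function on cube-free ideals with
\[
\rho(\fp)=\frac{\delta(\fp)-\delta(\fp^2)}{1-\delta(\fp)}
=\frac{\Nm\fp-1}{\Nm\fp^2},\qquad
\rho(\fp^2)=\frac{\delta(\fp^2)}{1-\delta(\fp)}=\frac1{\Nm\fp^2}.
\]
Given $H\ge2$ and $Y\ge2$, let $g_Y$ be the completely multiplicative
function with
\[
g_Y(\fp)=\begin{cases}\Nm\fp^{-1/\log Y}&\text{if }Y<\Nm\fp\le Y^H,\\
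0&\text{otherwise}.\end{cases}
\]

\begin{lemma}\label{lem:sieve}
There are constants $H\ge2$ and $C\ge1$ with the following property. Let
$\cP$ be any finite set of primes, $\fd$ a cube-free $\cP$-ideal and
$u\in[\frac12,1]$. Then, for all $Y$ sufficiently large in terms of $\cP$,
\[
C^{-1}\rho(\fd)\le\sum_{\bar\fa=\fd}\ \sum_{\fr\ne1}
\nu(\fa\fr)\,u^{\Omega(\fr)}g_Y(\fr)\le C\rho(\fd).
\]
\end{lemma}
It will be essential that $H$ and $C$ do not depend on $\cP$.
\begin{proof}
Let $x$ be large in terms of $\cP$. Let $\mathcal S(x)$ be the set of
$\gamma$ with $\fn(\gamma)=\fa\fr$, where $\bar\fa=\fd$ and every prime
factor of $\fr$ has norm greater than $x$. The condition at the primes of
$\cP$ is detected by inclusion--exclusion over cube-free $\cP$-ideals. We
sift by the remaining primes of norm at most $x$, using \eqref{eq:mjd} and
the fundamental lemma of the sieve \cite[Ch.~6]{FI} with level $x^{s_0}$.
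Since $\delta(\fp)\le1/\Nm\fp$, the sieve has dimension at most $1$,
uniformly in $\cP$. So for a suitable constant $s_0$ we get
\[
m_j(\mathcal S(x))=\kappa\,\alpha\rho(\fd)\prod_{\Nm\fp\le x}(1-\delta(\fp))
+O_\cP(x^{s_0}e^{-\eta_0j})
\]
for some $\kappa\in[\frac12,\frac32]$. Put $A=(s_0+1)/\eta_0$. By Mertens'
theorem for $K$,
\begin{equation}\label{eq:sifted}
m_j(\mathcal S(x))\asymp\frac{\rho(\fd)}{\log x}\qquad(j\ge A\log x),
\end{equation}
with implied constants independent of $\cP$. We take $H=2AB$.

Consider the upper bound. If $\gamma$ contributes to the sum then
$\Nm\fn(\gamma)>Y$, so by Lemma~\ref{lem:height}(a) only
$j\ge B^{-1}\log Y$ occur. Moreover $\gamma\in\mathcal S(Y^{1/(AB)})$, and
$g_Y(\fr)\le e^{-\beta j/\log Y}$ unless $\gamma\in\mathcal B_j$. The sum is
therefore
\[
\ll\sum_{j\ge B^{-1}\log Y}\Bigl(\frac{\rho(\fd)}{\log Y}
e^{-\beta j/\log Y}+m_j(\mathcal B_j)\Bigr)\ll\rho(\fd)
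\]
once $Y$ is large in terms of $\cP$.

For the lower bound, keep only $A\log Y\le j\le2A\log Y$ and
$\gamma\in\mathcal S(Y)\setminus\mathcal B_j$. For these, $\fr\ne1$ and
$\Nm\fr\le Y^H$, and all prime factors of $\fr$ have norm greater than $Y$.
Hence $u^{\Omega(\fr)}g_Y(\fr)\ge(2e)^{-H}$. Now apply \eqref{eq:sifted}
with $x=Y$, together with Lemma~\ref{lem:height}(b).
\end{proof}

\section{Coefficients of a non-vanishing power series}
Let $g$ be a finitely supported function on the primes with
$|g(\fp)|\le1$. Extend it completely multiplicatively, and put
\[
F(g)=\sum_{\fn\ne0}\nu(\fn)g(\fn).
\]
The sum converges absolutely by \eqref{eq:finite}. The following
proposition is the main step of the paper. Its proof uses nothing about
$\nu$ beyond non-negativity, $\nu(1)>0$, \eqref{eq:finite} and
Lemma~\ref{lem:sieve}.

\begin{proposition}\label{prop:rigid}
Suppose that $F(g)\ne0$ for every finitely supported $g$ with
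$|g(\fp)|<1$ for all $\fp$. Then $\nu(\fs)\ll\rho(\fs)$, uniformly for
squarefree ideals $\fs$.
\end{proposition}

For comparison, the coefficient at $s=1$ of a squarefree integer $n$ in
$\zeta(2s-1)/\zeta(2s)$ is exactly $\prod_{p\mid n}(p-1)/p^2$.

We first isolate the function theory. Let $\mathbb D$ be the open unit
disc.

\begin{lemma}\label{lem:factor}
For each $k\ge0$, let $F_k(z;u_1,\ldots,u_k)$ be holomorphic and
non-vanishing on $\mathbb D^r\times\mathbb D^k$. Suppose that
\begin{enumerate}[(a)]
\item $|F_k|\le M^{k+1}$ for some constant $M$, and
\item setting any one $u_i$ equal to $0$ in $F_k$ gives $F_{k-1}$ in the
remaining variables, taken in order.
\end{enumerate}
Then $F_k(z;u_1,\ldots,u_k)=F_0(z)\prod_{i=1}^kQ(z;u_i)$, where $Q=F_1/F_0$.
\end{lemma}
\begin{proof}
Choose logarithms $G_k=\log F_k$ that agree at the origin. They also
satisfy (b), so
\[
G_k=G_0(z)+\sum_{j\ge1}\ \sum_{a_1,\ldots,a_j\ge1}b_{a_1,\ldots,a_j}(z)
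\sum_{i_1<\cdots<i_j\le k}u_{i_1}^{a_1}\cdots u_{i_j}^{a_j},
\]
with coefficients $b_{a_1,\ldots,a_j}$ that do not depend on $k$. We must
show that they vanish for $j\ge2$.

Suppose that one does not. Among the non-zero coefficients with the same
total degree $a_1+\cdots+a_j$, choose one for which $j$ is largest. Take
$k=jm$. Set the first $m$ variables $u_i$ equal to $t_1$, the next $m$
equal to $t_2$, and so on. By the maximality of $j$, the coefficient of
$t_1^{a_1}\cdots t_j^{a_j}$ in the resulting function is
$m^jb_{a_1,\ldots,a_j}(z)$.

On the other hand, if $G$ is holomorphic on a unit polydisc and
$\Re G\le M'$, then its non-constant Taylor coefficients are at most
$2(M'-\Re G(0))$ in modulus. Indeed, they are read off from the Fourier
coefficients of the non-negative function $M'-\Re G$ on tori. By (a), this
bound is $O(m)$ in our case, with $j$ and $M$ fixed. Letting $m\to\infty$
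gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Fix a finite set of primes $\cP_0$. Regard $z\in\mathbb D^{\cP_0}$ as a
function on the primes supported in $\cP_0$, and write
$z^\fs=\prod_{\fp\mid\fs}z_\fp$ for a squarefree $\cP_0$-ideal $\fs$. Let
$Y_1<\cdots<Y_k$ be integers, each sufficiently large in terms of $\cP_0$
and its predecessors, and put
\[
\Phi(z;u_1,\ldots,u_k)=F(z+u_1g_{Y_1}+\cdots+u_kg_{Y_k}).
\]
The argument of $F$ is a sum of functions on the primes with disjoint
supports. Let $\cP$ be the union of $\cP_0$ and the sets of primes
supporting $g_{Y_1},\ldots,g_{Y_{k-1}}$, and let
$g=z+\sum_{i<k}u_ig_{Y_i}$. Then
\begin{equation}\label{eq:Delta}
\Delta:=\Phi-\Phi|_{u_k=0}
=\sum_{\fa\text{ a }\cP\text{-ideal}}g(\fa)
\sum_{\fr\ne1}\nu(\fa\fr)\,u_k^{\Omega(\fr)}g_{Y_k}(\fr).
\end{equation}
We draw two conclusions from Lemma~\ref{lem:sieve}.

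First, $1+\rho(\fp)+\rho(\fp^2)=1+1/\Nm\fp$, and the product of this over
$Y<\Nm\fp\le Y^H$ is at most $2H$ for large $Y$. So on the polydisc
\[
|\Delta|\le C\prod_{\fp\in\cP}\Bigl(1+\frac1{\Nm\fp}\Bigr)
\ll_{\cP_0}(2H)^{k-1}.
\]
Summing over $k$ gives
\begin{equation}\label{eq:growth}
|\Phi|\ll_{\cP_0}(2H)^k.
\end{equation}

Second, set $u_1=\cdots=u_k=\frac12$, and let $[z^\fs]$ denote the
coefficient of $z^\fs$. In \eqref{eq:Delta}, group the $\fa$ according to
$\bar\fa$. For an upper bound, replace $g(\fp)^e$ by $1$ when $e\ge2$. For a
lower bound, discard such terms. This gives
\begin{align*}
[z^\fs]\Delta&\le C\rho(\fs)\prod_{\fp\in\cP\setminus\cP_0}
\bigl(1+g(\fp)\rho(\fp)+\rho(\fp^2)\bigr),\\
\Delta|_{z=0}&\ge C^{-1}\prod_{\fp\in\cP\setminus\cP_0}
\bigl(1+g(\fp)\rho(\fp)\bigr).
\end{align*}
Hence, with $C_1=C^2\prod_\fp(1+\Nm\fp^{-2})$,
\begin{equation}\label{eq:ratio}
\Delta|_{z=0}\ge C^{-1}\qquad\text{and}\qquad
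0\le[z^\fs]\Delta\le C_1\rho(\fs)\,\Delta|_{z=0}.
\end{equation}
The constant $C_1$ is independent of $k$ and $\cP_0$.

We now pass to a limit in which the blocks can be told apart only by their
order, as in the spreading models of Brunel and Sucheston \cite{BS}. Fix a
non-principal ultrafilter on the positive integers, and take limits along
it:
\[
F_k=\lim_{Y_1}\lim_{Y_2}\cdots\lim_{Y_k}\Phi.
\]
By \eqref{eq:growth} and Montel's theorem, each limit exists locally
uniformly on the polydisc. All the functions involved equal $\nu(1)\ne0$ at
the origin. So by our hypothesis and Hurwitz's theorem, $F_k$ has no zeros.
Condition (a) of Lemma~\ref{lem:factor} follows from \eqref{eq:growth}.
Condition (b) holds because $\Phi$ does not depend on $Y_i$ when $u_i=0$,
and every limit is taken along the same ultrafilter.

By Lemma~\ref{lem:factor},
$F_k(z;\frac12,\ldots,\frac12)=F_0(z)Q(z)^k$, where $Q(z)=Q(z;\frac12)$. The
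limit of $\Delta$ is thus $F_0(Q-1)Q^{k-1}$. From \eqref{eq:ratio} we get
$Q(0)>1$ and, for all $k\ge1$,
\begin{equation}\label{eq:limit}
0\le[z^\fs]\left(\frac{F_0(z)}{F_0(0)}\cdot\frac{Q(z)-1}{Q(0)-1}
\cdot\Bigl(\frac{Q(z)}{Q(0)}\Bigr)^{k-1}\right)\le C_1\rho(\fs).
\end{equation}
Suppose that $[z^\fs]Q\ne0$ for some squarefree $\fs\ne1$, and choose $\fs$
minimal under divisibility. The coefficient in \eqref{eq:limit} is then
$(k-1)[z^\fs]Q/Q(0)$ plus a quantity independent of $k$. This is impossible,
since it remains bounded. So $Q$ is constant modulo the ideal generated by
the $z_\fp^2$, and \eqref{eq:limit} reduces to
\[
\frac{\nu(\fs)}{\nu(1)}=\frac{[z^\fs]F_0}{F_0(0)}\le C_1\rho(\fs).
\]
As $\cP_0$ was arbitrary, the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
The functions $\varphi$ and $L$ have the same zeros in $\Re(s)>1$. Call a
number $\sigma>1$ \emph{free} if $\inf_{t\in\R}|L(\sigma+it)|>0$. There are
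three steps.
\begin{enumerate}[(1)]
\item If there are free numbers arbitrarily close to $1$, then the
hypothesis of Proposition~\ref{prop:rigid} holds.
\item The conclusion of Proposition~\ref{prop:rigid} is false.
\item If $\sigma$ is not free, then $L$ has many zeros near the line
$\Re(s)=\sigma$.
\end{enumerate}
The last step is classical, and is used in the same way in \cite{SW,BT}.

\medskip
For step (1), let $\mathbb K$ be the field of fractions of $R$. We need some
homomorphisms defined on $\mathbb K^\times$. A Noetherian local domain that
is not a field is dominated by a discrete valuation ring of its field of
fractions. Applying this to $R_{\ker\theta}$, we obtain a homomorphism
$v_0:\mathbb K^\times\to\Z$ that is non-negative on $R\setminus\{0\}$ and is
positive there exactly on $\ker\theta$. (If $\theta$ is injective, take
$v_0=0$.) For each $\fp$, extend $\ord_\fp$ to $\overline\Q$. Then
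$\ord_\fp\circ\,\theta$ is a homomorphism from $R_{\ker\theta}^\times$ to
$\Q$. Since $\Q$ is divisible, it extends to a homomorphism
$v_\fp:\mathbb K^\times\to\Q$. Thus $v_0(c(\gamma))=0$ if and only if
$\fn(\gamma)\ne0$, and in that case
$v_\fp(c(\gamma))=\ord_\fp\fn(\gamma)$.

Let $\sigma$ be free and let $\cP$ be a finite set of primes. For
$|\zeta|\le1$ and $\xi\in\R^\cP$, put
\[
\Psi(\zeta,\xi)=\sum_{\gamma\in\cC}c(\gamma)^{-2\sigma}\,
\zeta^{v_0(c(\gamma))}\prod_{\fp\in\cP}e^{i\xi_\fp v_\fp(c(\gamma))}.
\]
When $|\zeta|=1$, this is the twist of $L(\sigma)$ by a unitary character of
the group generated by the $c(\gamma)$. By Kronecker's theorem it is a limit
of values $L(\sigma+it)$, so it is non-zero. The winding number of
$\zeta\mapsto\Psi(\zeta,\xi)$ on the unit circle is therefore independent of
$\xi$. At $\xi=0$, the terms with $\fn(\gamma)=0$ contribute $O(1)$ by
Lemma~\ref{lem:height}(b), and the other terms sum to
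$\alpha/(\sigma-1)+O(1)$. So the winding number is $0$ if $\sigma$ is close
enough to $1$, and $\Psi(0,\xi)\ne0$ by the argument principle. In other
words, the power series
\[
F_{\sigma,\cP}(z)=\sum_{\fn(\gamma)\ne0}c(\gamma)^{-2\sigma}
\prod_{\fp\in\cP}z_\fp^{\ord_\fp\fn(\gamma)}
\]
has no zeros on the torus $|z_\fp|=1$.

Now let one variable $z_\fp$ go round the unit circle while the others
equal $1$. We have $\delta(\fp)\le\frac13$. So by \eqref{eq:Ld}, the terms
involving $z_\fp$ total at most $\frac13\alpha/(\sigma-1)+O(1)$ in modulus,
and the others sum to at least $\frac23\alpha/(\sigma-1)-O(1)$. The winding
number is again $0$ if $\sigma$ is close enough to $1$, and how close does
not depend on $\fp$ or $\cP$. It follows that $F_{\sigma,\cP}$ has no zeros
in the closed polydisc (compare \cite[\S4.7]{Ru}). To see this, replace the
circles by discs one variable at a time. At each stage the other variables
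range over a connected set containing $(1,\ldots,1)$, so the winding number
in the current variable is $0$, and the argument principle applies.

Fix a finite set $\cP_0\subset\cP$, and put $z_\fp=0$ for
$\fp\in\cP\setminus\cP_0$. Let $\cP$ increase to the set of all primes, and
then let $\sigma\to1$ through free numbers. By \eqref{eq:finite} the limit is
$F(z)$, and both limits are uniform for $z\in\mathbb D^{\cP_0}$. The limit
functions are positive at the origin, so by Hurwitz's theorem they have no
zeros in $\mathbb D^{\cP_0}$. This completes step (1).

\medskip
For step (2), let $n$ be the product of the rational primes $p\le x$ not in
$S$. Then $c(W^n)=nw$, and the ideal $\fn(W^n)=n\cO$ is squarefree. Hence
\[
\nu(n\cO)\ge(nw)^{-2},\qquad\text{whereas}\qquad
\rho(n\cO)=n^{-[K:\Q]}\prod_{\fp\mid n}\Bigl(1-\frac1{\Nm\fp}\Bigr)
\ll\frac1{n^2\log x}.
\]
Here, and only here, we have used $K\ne\Q$. So $\nu/\rho$ is unbounded on
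squarefree ideals. Together with step (1), this shows that there is an
$\eta>0$ such that no $\sigma\in(1,1+\eta]$ is free.

\medskip
For step (3), let $1<\sigma_1<\sigma_2\le1+\eta$ and
$\sigma=\frac12(\sigma_1+\sigma_2)$. Choose $t_k$ with
$L(\sigma+it_k)\to0$. After passing to a subsequence, $c(\gamma)^{-2it_k}$
tends to a limit $\chi(c(\gamma))$ for every $\gamma$. Then $L(s+it_k)$ tends
to
\[
L_\chi(s)=\sum_{\gamma\in\cC}\chi(c(\gamma))c(\gamma)^{-2s},
\]
uniformly for $\Re(s)\ge\sigma_1$. This Dirichlet series has non-zero
coefficients and vanishes at $\sigma$. Choose a circle about $\sigma$, inside
the strip $\sigma_1<\Re(s)<\sigma_2$, on which $|L_\chi|\ge\varepsilon>0$.
Fix $k$ such that $|L(s+it_k)-L_\chi(s)|<\varepsilon/2$ on this circle. By
almost periodicity, the set of $\tau$ with
\[
|L(s+i\tau)-L(s)|<\varepsilon/2\qquad(\Re(s)\ge\sigma_1)
\]
meets every interval of some fixed length. For each such $\tau$, Rouch\'e's
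theorem gives a zero of $L(s+it_k+i\tau)$ inside the circle. This produces
$\gg T$ zeros up to height $T$, and proves Theorem~\ref{thm:main}.\qed

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
The group $G_q$ has one cusp. Its invariant trace field contains
$2\cos(2\pi/q)$, which is irrational unless $q\in\{3,4,6\}$. So the first
assertion follows from Theorem~\ref{thm:main}. For $q=3$ we have
$L(s)=\zeta(2s-1)/\zeta(2s)$. For $q=4$ and $q=6$, the group is conjugate to
the Fricke extension of $\Gamma_0(p)$ with $p=q/2$, and
\[
L(s)=\frac{1+p^{1-s}}{1+p^s}\cdot\frac{\zeta(2s-1)}{\zeta(2s)}.
\]
None of these functions vanishes for $\Re(s)>1$.
\end{proof}

\end{document}
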